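\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\C{{\bf C}}\def\Z{{\bf Z}}\def\PP{{\bf P}}\def\K{{\bf K}}
\def\F{{\cal F}}\def\M{{\cal M}}\def\OO{{\cal O}}\def\R{{\cal R}}
\def\CC{{\cal C}}\def\A{{\sf A}}\def\e{\epsilon}
\def\la{\langle}\def\ra{\rangle}
\newcommand{\st}[2]{\vskip 0.1in\noindent{\bf #1 }{\it #2}\vskip 0.1in}
\newcommand{\pf}{\noindent{\bf Proof: }}

\begin{document}
\begin{center}
{\LARGE Vanishing cycles, descendants and Gromov-Witten invariants of 3-folds under conifold transitions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\tableofcontents

\section{Introduction}

This paper concerns the Gromov-Witten theory of a projective 3-fold $M$ under a small transition. In this surgery one contracts finitely many rational curves to get a singular 3-fold $M_s$, and then smooths $M_s$ to a 3-fold $M_e$. There is a natural map $\varphi_e:H_2(M,\Z)\to H_2(M_s,\Z)=H_2(M_e,\Z)$. Li and Ruan \cite[Theorem B]{LR} proved that, for $B\neq0$ and corresponding even classes $\alpha_j$,
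\begin{equation}\label{LR}
\la\alpha_1,\dots,\alpha_n\ra^{M_e}_{g,B}=\sum_{\varphi_e(A)=B}\la\alpha_1,\dots,\alpha_n\ra^M_{g,A}.
\end{equation}
For a Calabi-Yau 3-fold this settles the matter. For a general 3-fold it omits two parts of the theory. The descendants of the identity cannot be moved away from the surgery. The vanishing spheres, and the classes which meet them, have no counterpart on $M$ at all. In both cases the dimension count behind (\ref{LR}) fails. We give a closed formula which covers both, in every genus and with no condition on $c_1$.

Except in Corollary A.2, the transition is a projective conifold transition. Thus $M_s$ has $k$ ordinary double points, $M$ is a projective small resolution with exceptional curves $\Gamma_1,\dots,\Gamma_k$, and $M_e$ is a nearby fiber of a projective smoothing over a curve. Cohomology has complex coefficients. A class on $M_s$ is pulled back to $M$ and to $M_e$ without change of notation. Let $L_i\in H^3(M_e)$ be dual to the $i$-th vanishing sphere, and let $(\,,\,)$ be the intersection form. Fix an ample divisor $D$ on $M$ and put $d_i=D\cdot\Gamma_i$. For a polynomial $F$ in the descendants $\tau_j(\alpha)$, set
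\begin{equation}\label{br}
\begin{split}
\la F\ra^{M_e}_B&=\sum_g u^{2g-2}\Big\la F\exp\Big(\sum_j w_j\tau_j(1)\Big)\Big\ra^\bullet_{g,B},\\
\la F\ra^{M}_B&=\sum_g\sum_{\varphi_e(A)=B}u^{2g-2}\Big\la F\exp\Big(\sum_j w_j\tau_j(1)+t\tau_0(D)\Big)\Big\ra^\bullet_{g,A}.
\end{split}
\end{equation}
Domains may be disconnected. We discard those with a connected component which has class zero in $H_2(M_s)$ and carries no insertion other than $\tau_0(D)$. By the divisor equation, the coefficient of a monomial in $u$ and $w$ in the second line is a series $\sum_A e^{tD\cdot A}P_A(t)$ with polynomials $P_A$. In general it is infinite.

\st{Definition 1.1:}{Such a series is regular if it converges absolutely and locally uniformly for ${\rm Re}\,t<0$ and extends holomorphically to $t=0$. A series in $u,w$ is regular if all its coefficients are.}

\noindent Put
$$G=\zeta(3)\Big(2\sum_{j\geq0}w_{j+3}\tau_j(pt)+u^{-2}(2w_0w_2+2w_1-w_1^2)\Big).$$
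From now on $F$ is a product of descendants of classes of positive degree on $M_s$.

\st{Theorem A}{The series $\la F\ra^M_B$ is regular, and
$$\la F\ra^{M_e}_B=\la e^{kG}F\ra^M_B\,\big|_{t=0}.$$}

\noindent For connected invariants this reads as follows.

\st{Corollary A.1:}{For $B\neq0$ and any $\alpha_j\in H^*(M_s)$,
$$\Big\la\prod_j\tau_{n_j}(\alpha_j)\Big\ra^{M_e}_{g,B}=\lim_{t\to0^-}\sum_{\varphi_e(A)=B}\Big\la e^{t\tau_0(D)}\prod_j\big(\tau_{n_j}(\alpha_j)+2k\zeta(3)\tau_{n_j-3}(pt\cdot\alpha_j)\big)\Big\ra^M_{g,A},$$
where $\tau_n=0$ for $n<0$.}

\st{Corollary A.2:}{Theorem A and Corollary A.1 hold for every small transition in the sense of \cite{LR}, with $k=\frac12(\chi(M)-\chi(M_e))$.}

This contains (\ref{LR}). The correction by $\zeta(3)$ cannot be dropped: for lines on a quadric, $\la\tau_1(pt)\ra_0=2$, so the uncorrected limit for $\tau_4(1)$ is irrational.

We turn to the vanishing cycles. Let $\e=\sqrt{-1}\,u$. For each $i$, evaluate symmetric functions at the power sums
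\begin{equation}\label{pn}
p_n=\e\,n!\,\tau_{n-1}(\Gamma_i).
\end{equation}
Let $s_{(a|b)}$ be the Schur function of the hook $(a+1,1^b)$. For a finite set $J$, define a linear map on polynomials in $x_j,y_j$ $(j\in J)$ by
$$\Big\{\prod_{j\in J}x_j^{a_j}y_j^{b_j}\Big\}_i=\det\left(\frac{(-1)^{b_l}s_{(a_j|b_l)}}{\e\,d_i\,t}\right)_{j,l\in J}.$$
Finally, put
$$g_a(x,y)=\frac{x^{a+1}-y^{a+1}}{(a+1)!\,(x-y)}.$$

\st{Theorem B}{Let $\delta_1,\dots,\delta_r\in H^3(M_e)$ and $1\leq i_1,\dots,i_r\leq k$. For $a_j,b_j\geq0$ put
$$\Theta=\sum_{\sigma\in S_r}{\rm sgn}(\sigma)\prod_{j=1}^r(L_{i_j},\delta_{\sigma(j)})\prod_{i=1}^k\Big\{\prod_{j:\,i_j=i}g_{a_j}(x_j,y_j)\,g_{b_{\sigma(j)}}(x_j,y_j)\Big\}_i.$$
Then $\la e^{kG}\Theta F\ra^M_B$ is holomorphic at $t=0$, and
\begin{equation}\label{main}
\Big\la\prod_{j=1}^r\tau_{a_j}(L_{i_j})\tau_{b_j}(\delta_j)\cdot F\Big\ra^{M_e}_B=\la e^{kG}\,\Theta\,F\ra^M_B\,\big|_{t=0}.
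\end{equation}}

For example, $\tau_1(L_i)\tau_1(\delta)$ is replaced by $(L_i,\delta)\big(2\tau_2(\Gamma_i)+\frac{u^2}{12}\tau_0(\Gamma_i)^3\big)/(d_it)$. The simplest case is a first moment version of (\ref{LR}).

\st{Corollary B.1:}{For $B\neq0$ and classes $\alpha_j$ of positive degree on $M_s$,
$$\la L_i,\delta,\alpha_1,\dots,\alpha_n\ra^{M_e}_{g,B}=(L_i,\delta)\sum_{\varphi_e(A)=B}\frac{D\cdot A}{D\cdot\Gamma_i}\,\la\Gamma_i,\alpha_1,\dots,\alpha_n\ra^M_{g,A}.$$}

Let $H^3(M_e)=E_2\oplus E_3\oplus E_4$ be Deligne's splitting of the weight filtration of the limit mixed Hodge structure.

\st{Corollary B.2:}{Consider a descendant invariant of $M_e$ in which each class of degree three lies in one of the $E_j$. It vanishes unless $E_2$ and $E_4$ occur equally often, and in that case it is given by (\ref{main}). Hence Theorems A and B express every descendant invariant of $M_e$ in terms of those of $M$.}

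We do not prove Theorem B for singularities worse than ordinary double points. We also treat only numerical invariants, and not classes on $\overline{\M}_{g,n}$.

Here is an outline of the proof. Degeneration reduces both theorems to identities in the space $\F$ of boundary conditions along a quadric surface. We compute in a family with a $\C^*$-action, in which the transition smooths a node of a fixed curve. There the theory of target curves of Okounkov and Pandharipande \cite{OP} applies. A determinant count shows that this one family detects every vector of $\F$. This gives Theorem A, and it identifies $\F$ as a module over the commuting operators $\tau_b(\Gamma)$. The two sides of (\ref{main}) then come from cocycles in the Koszul complex of this module, and we show that they are cohomologous.

Formula (\ref{LR}) was reproved algebraically by Liu and Yau \cite{LY}. Lin and Wang \cite{LW} treat stationary descendants of classes which extend over the degeneration. Iritani and Xiao \cite{IX} describe the even quantum cohomology of $M_e$ as a subquotient of that of $M$. Lee, Lin and Wang \cite{LLW} relate the exceptional curves to the limit Hodge structure in the Calabi-Yau case. The constant $\zeta(3)$ is the one suggested by Iritani's Gamma class \cite{I}. Vanishing cohomology in degenerations was studied in \cite{ABPZ}, \cite{Ob} and \cite{MR}, which give algorithms and structural results rather than a transition formula. The use of points on expanded targets in Section 3 follows the last two papers. The product $N_{\lambda\mu}$ of Section 4 is familiar from the topological vertex \cite{IK}. The appearance of Schur functions was suggested by large $N$ duality \cite{GV}, and the degree count in Section 5.1 imitates the usual proof of the Kac determinant formula.

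Section 2 sets up the relative theory, and Section 3 gives the gluing formula which we need. The test families are computed in Section 4. The local identities are established in Section 5, and the theorems are deduced in Section 6.

\section{Conifold transitions and relative invariants}

Let $Z=\PP^1\times\PP^1$, with ruling classes $h_1,h_2$. Put $H=h_1+h_2$ and $\gamma=\frac12(h_1-h_2)$, so that $\gamma H=0$ and $\int\gamma^2=-\frac12$. There are embeddings $\iota$ of $Z$, with normal bundle $\OO(H)$, in $P=\PP(\OO(-1)^2\oplus\OO)$ and in the quadric 3-fold $Q$. Let $\Gamma\subset P$ be the zero section, and let $h$ be the pullback to $P$ of its point class, with $h|_Z=h_1$. We extend $\gamma$ to $P$ as $h-\frac12[Z]$. The class $-2\iota_*\gamma$ is $\Gamma$ on $P$ and zero on $Q$. The {\em tube} is the bundle $R=\PP(\OO(H)\oplus\OO)$ over $Z$.

Let $M_b$ be the blow-up of $M_s$ at its nodes, with exceptional divisors $Z_i$. Deformation to the normal cone degenerates $M$ to $M_b$ with a copy of $P$ attached along each $Z_i$. Near a node the smoothing is $X_1X_2-X_3X_4=\pi^m$, and after a base change $m$ is even. Blowing up singular points repeatedly gives a semistable degeneration of $M_e$ to $M_b$ with a chain $R\cup\dots\cup R\cup Q$ attached along each $Z_i$.

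Let $\C^*$ act on the $X_j$ with weights $(1,-1,0,0)$, and hence on $Z,P,Q,R$. Lift $h_1,h_2$ with weights $\pm\frac12$. The relations above then hold equivariantly. The fixed locus of $P$ consists of two points and two lines. The lines meet $\Gamma$ at $o_1$ and $o_2$, where $\gamma$ has weights $\frac12$ and $-\frac12$. We take $pt=[o_2]$ on $P$, and the class of a point of the fixed conic on $Q$. Until the end of Section 5 the invariants of $P,Q,R$ are equivariant, with the parameter set to $1$. When $M_b$ has no action, they are glued to it through their nonequivariant limits.

We use Jun Li's relative invariants and degeneration formula \cite{Li}, \cite{AF1}. Let $\F$ have as a basis the weighted partitions $\eta=\{(m_j,e_j)\}$, where $m_j\geq1$ and $e_j\in\{1,h_1,h_2,h_1h_2\}$. Put $|\eta|=\sum m_j$. Disconnected invariants of $(P,Z)$ or $(Q,Z)$, weighted by $u^{2g-2}$ and summed over curve classes, are the coordinates of a vector in $\F$. Those of $(M_b,\bigcup Z_i)$ over a class $B$ form a covector on $\F^{\otimes k}$. Those of $R$ relative to both sections form an operator. We absorb the factors of the degeneration formula in the covectors and operators, so that gluing is composition. Components without relative markings are discarded by the rule used in (\ref{br}).

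Give degrees by
$$\deg\eta=\sum_j(2m_j+1-\deg_\C e_j),\quad\deg\tau_j(\alpha)=j-1+\deg_\C\alpha,\quad\deg w_j=1-j.$$
By the dimension axiom, insertions of degree $n$ give a vector or operator of degree at most $n$. Its part of degree $n$ is the nonequivariant limit.

Let $\K=\C((u))$, $q=e^t$ and $\R=\K[\tau_j(pt),\tau_j(\Gamma)]$. For $f\in\R$, let $V(f)$ be the vector of $P$ with the insertion $f\exp(\sum w_j\tau_j(1)+t\tau_0(\gamma))$. For $f\in\K[\tau_j(pt)]$, define $|Q;f\ra$ in the same way without $t$, and put $|Q\ra=|Q;1\ra$. Let $\la M_b;F|$ be the covector with the insertion
$$F\exp\Big(\sum w_j\tau_j(1)+t\tau_0\big(D+\textstyle\frac12\sum d_iZ_i\big)\Big).$$
Only finitely many curve classes contribute to it, since $-\sum Z_i$ is ample over $M_s$. So its coefficients are entire in $t$. The divisor in the exponent restricts to $d_i\gamma$ on $Z_i$, and together with the classes $d_i\gamma$ on the copies of $P$ it is a specialization of $D$. Therefore
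\begin{equation}\label{glue}
\Big\la F\prod_i f_i\Big\ra^M_B=\la M_b;F|\bigotimes_iV(f_i)\big|_{t\to d_it},\qquad
\la F\ra^{M_e}_B=\la M_b;F|_{t=0}\,|Q\ra^{\otimes k}.
\end{equation}
The second formula uses part (i) of the next lemma.

\st{Lemma 2.1:}{Insert $\exp(\sum w_j\tau_j(1)+\sum c_a\tau_a(\gamma))$ in the tube.\\
(i) With no other insertion, the operator is the identity.\\
(ii) Let $\CC_b(c)$ be the operator with the further insertion $\tau_b(-2\gamma[Z])$, where $Z$ is either section. These operators commute. The derivative $\partial\CC_b/\partial c_a$ is $-2$ times the rubber operator with $\tau_a(\gamma)\tau_b(\gamma)$. In particular it is symmetric in $a$ and $b$.\\
(iii) $V(\tau_b(\Gamma)f)=\CC_b(t,0,0,\dots)V(f)$ and $\CC_b(0)|Q\ra=0$.}

\pf The operator in (i) is idempotent by the degeneration formula. It is invertible, because modulo $w$, $c$, nonzero classes of $Z$ and higher order in $u$ only totally ramified covers of fibers contribute. Since $\gamma H=0$, the class $\gamma[Z]$ is the same for the two sections. So both products of $\CC_b$ and $\CC_{b'}$ equal the tube with both insertions. The rest of (ii) is the rigidification lemma \cite[\S1.5]{MP}. For (iii), degenerate to the normal cone of $Z$ and let $-2\iota_*\gamma$ specialize to the tube. $\Box$
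\vskip 0.1in

Let $\theta_0,\dots,\theta_N$ be anticommuting variables, with $N$ as large as needed and $\deg\theta_b=-b-1$. Put
$$\kappa(c)=\sum_b\theta_b\CC_b(c),\qquad\kappa=\kappa(0),\qquad K_a=\frac{\partial\kappa}{\partial c_a}(0).$$
Differentiate $\kappa(c)^2=0$ once and twice. This shows that the $K_a$ anticommute with the Koszul differential $\kappa$, and that they anticommute with each other on its cohomology.

\section{A gluing formula for vanishing cycles}

This section does not use the resolution $M$, and $t=0$. Write the central fiber of the semistable family $\pi:{\cal X}\to\Delta$ as $Y_0\cup Y_1$, where $Y_0\supset M_b$ and $Y_1$ are the unions of alternate components. Let $x$ and $y$ be the canonical sections vanishing on $Y_1$ and $Y_0$. Choose metrics with $|x||y|=|\pi|$.

The circle bundle $\widetilde Z$ over the double locus is a hypersurface in $M_e$, which we coorient by $d\log|x|$. A class $\delta\in H^3(M_e)$ is represented on $\widetilde Z$ by an invariant form $\varpi\wedge\rho+\rho'$. Here $\varpi$ is a connection form equal to $d\arg x/2\pi$ on the fibers, and $\rho,\rho'$ come from the base. The class of the residue $\rho$ is killed by $H$, so it is a multiple of $\gamma$ on each component.

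Over $Z_i$ the bundle $\widetilde Z$ is $S^2\times S^3$, and the push-forward of $\gamma$ from it is a nonzero multiple of $L_i$. Both sides of (\ref{main}) are linear in each $L_{i_j}$, so we may rescale $L_i$ to be this push-forward. Then $(L_i,\delta)=\int_{Z_i}\gamma\rho$, that is,
\begin{equation}\label{res}
\rho|_{Z_i}=-2(L_i,\delta)\gamma.
\end{equation}

Given insertions $\tau_{b_j}(\delta_j)$, take anticommuting variables $\vartheta_j$. At the $i$-th node substitute $\theta_b=\sum_{j:\,b_j=b}(L_i,\delta_j)\vartheta_j$, and call the resulting operators $\kappa^{(i)}$ and $K^{(i)}_a$.

\st{Proposition 3.1:}{(i) $\la M_b;F|\sum_i\kappa^{(i)}=0$.\\
(ii) The left side of (\ref{main}) is the coefficient of $\vartheta_1\cdots\vartheta_r$ in
$$\la M_b;F|\,K^{(i_1)}_{a_1}\cdots K^{(i_r)}_{a_r}\,|Q\ra^{\otimes k}.$$
If some of the insertions $\tau_{b_j}(\delta_j)$ are left out, the invariant is zero.\\
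The same holds equivariantly if $\C^*$ acts on the fibers of $\pi$, extending the action of Section 2.}

\pf (i) The class $\delta$ is defined on $M_b-\bigcup Z_i$, so its residues push forward to zero in $H^4(M_b)$. By (\ref{res}), $\la M_b;F|\sum_i(L_i,\delta)\CC_b^{(i)}$ is a covector with $\tau_b$ of the zero class inserted.

(ii) Fix the genus, the class and all $n$ insertions. Let the markings $1,\dots,r$ carry the $L_{i_j}$. Let ${\cal W}\to\Delta$ be the space of $n$ points on expansions of $\cal X$ \cite{AF2}. It is a semistable model of $M_e^n$. Its charts correspond to orderings of the points near the double locus, and the $l$-th of $m$ such points has $x=z_0\cdots z_{l-1}$ and $y=z_l\cdots z_m$. Cap the virtual class of the family with the $\psi$ classes and push it forward. This gives a class $\Omega\in H^*({\cal W})$.

An ordered partition $I=(I_0,\dots,I_{r+1})$ of the markings, with $j\in I_j$ for $1\leq j\leq r$, defines a stratum $W_I$. On it $I_0$ lies in $Y_0$, $I_{r+1}$ lies in $Y_1$, and $I_j$ lies in the $j$-th inserted bundle. This stratum is a transverse intersection of $r+1$ components of the central fiber. Apply \cite[Theorem 3.15]{Li} to the first of them, and its analogue for relative maps \cite{Ka} to the others. It follows that integrals of $\Omega$ over $W_I$ are given by the degeneration formula for the chain consisting of $Y_0$, $r$ rubbers and $Y_1$.

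It remains to move the integral from $M_e^n$ to these strata. Let ${\cal X}^+$ and ${\cal W}^+$ be the closures of $\{\pi>0\}$ in the real oriented blow-ups along the central fibers. They are manifolds with corners, and the projections ${\cal W}^+\to{\cal X}^+$ are smooth. The space ${\cal X}^+$ is homotopy equivalent to $M_e$, and its corner is $\widetilde Z$. Represent each $\delta_j$ by a closed form on ${\cal X}^+$ which is invariant on $\widetilde Z$. Represent $\Omega$ by a closed form on $\cal W$, the classes in $F$ by closed forms on $\cal X$, and $\gamma$ by a closed form near the double locus.

Put $v_0=|x_1|$, $v_j=|x_{j+1}|/|x_j|$ for $0<j<r$, and $v_r=|y_r|$. For small $c>0$ the set $\{v_0=\dots=v_r=c\}\subset{\cal W}^+$ is a copy of $\widetilde Z^r\times M_e^{n-r}$. The invariant is the integral of the product of our forms over this set, with $\gamma$ on $Z_{i_j}$ in place of $L_{i_j}$. Near $\{v=0\}$, in suitable coordinates, the $v_j$ are products of disjoint sets of boundary coordinates. As $c\to0$, each hypersurface $\{v_j=c\}$ tends as a current to the boundary of its orthant. So the invariant is the sum of the integrals over the faces of ${\cal W}^+$ lying over the $W_I$.

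Over the interior of $W_I$ this face is a principal $(S^1)^r$-bundle. The $j$-th circle rotates $\widetilde Z$ at the points of $I_j$ and fixes the other points. Its generator has nonzero contraction only with the forms $\delta_l$ whose marking lies in $I_j$. Hence the integral along the fibers vanishes unless each of $I_1,\dots,I_r$ contains such a marking. This proves the vanishing statement.

Otherwise $I_j$ contains the marking of $\delta_{\sigma(j)}$ for a permutation $\sigma$, and integration along the fibers replaces each $\delta_l$ by its residue. The sign is ${\rm sgn}(\sigma)$, because $d\log|x_j|\wedge d\arg x_j$ is the complex orientation. By Lemma 2.1(i), the two markings in a rubber must lie over the same $Z_i$, and all other tubes may be deleted. By (\ref{res}) and Lemma 2.1(ii), the $j$-th rubber gives $(L_{i_j},\delta_{\sigma(j)})\,\partial\CC_{b_{\sigma(j)}}/\partial c_{a_j}$. This is the formula. In the equivariant case, use invariant metrics and equivariant forms. $\Box$

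\section{Two test families}

\subsection{Target curves}

Let $\Sigma$ be a smooth projective curve with point class $\omega$ and Euler characteristic $\chi$. Let ${\cal Z}_\Sigma$ be its disconnected even potential, with genus parameter $\e$. We regard $\tau_j(\omega)$ as the derivative in the corresponding variable. The coefficients of
$$\A(z)=\sum_{j\geq0}(w_j-\delta_{j1})(-z)^{-j}+\e^2\sum_{j\geq0}z^{j+1}\tau_j(\omega)$$
are commuting operators. For a partition $\lambda$, put $\mathfrak S_\lambda=\{\lambda_j-j+\frac12: j\geq1\}$ and $\A_\lambda(z)=\e\sum_{x\in\mathfrak S_\lambda}e^{\e xz}$, expanded at $\e z=0$. The coefficients of $z,z^2,\dots$ in $\A_\lambda$ are algebraically independent functions of $\lambda$, and they separate partitions. Write $[z^m]$ for the coefficient of $z^m$, and put
$${\sf H}_n(\A_1,\A_2)=\sum_{j=0}^n\A_1^{(j)}(z)\A_2^{(n-j)}(-z),\qquad{\sf X}_n(\A)=\frac1{2\e^2}[z^0]{\sf H}_n(\A,\A).$$
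We need Theorems 1, 3 and 4 of \cite{OP}. In this notation they give the following.

\begin{description}
\item[(C1)] At $w=0$, the degree $d$ invariant of a polynomial $f(\A)$ is
$\sum_{|\lambda|=d}\big(\frac{\dim\lambda}{d!\,\e^d}\big)^\chi f(\A_\lambda)$.
\item[(C2)] $({\cal L}_n+\chi{\sf X}_n){\cal Z}_\Sigma=0$ for $n\geq-1$. Here ${\cal L}_n$ is a first order operator independent of $\Sigma$, and $[{\cal L}_n,\A]=-z\A^{(n+1)}$. When the variables of the $\tau_j(\omega)$ are set to zero, ${\cal L}_n$ becomes
$$\Xi_n=-(n+1)!\frac{\partial}{\partial w_{n+1}}+\sum_{l\geq1}\frac{(l+n)!}{(l-1)!}\,w_l\frac{\partial}{\partial w_{l+n}}.$$
\item[(C3)] Let $\Sigma$ be elliptic and let $\alpha,\beta$ be a basis of $H^1(\Sigma)$. In the presence of even insertions, $\prod_j\tau_{a_j}(\alpha)\tau_{b_j}(\beta)$ can be replaced by $\det\big(U_{a_j+b_l}/a_j!\,b_l!\big)$, where the $U_n$ are linear in $\A$ with coefficients in $\K[[w]]$.
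\end{description}

To read off (C3), let $X^a$ stand for $a!\tau_a(\alpha)$, and put $v=1-\sum_{l\geq1}w_lX^{l-1}/(l-1)!$. Up to a constant, the odd constraints of \cite{OP} say that the insertion $X^nv$ acts as the odd derivation $b!\tau_b(\beta)\mapsto(n+b)!\tau_{n+b-1}(\omega)$, where $\tau_{-1}(\omega)=w_0/\e^2$. Now divide by $v$.

\subsection{The families}

Let $S'$ be the blow-up of $\PP^1\times\PP^1$ at $(0,0)$. Let $\pi':S'\to\PP^1$ be the first projection, and let $\C^*$ scale the second factor. The fixed locus consists of two sections and the node $o$ of the singular fiber. Let $S\to\PP^1$ be a fibered surface, with trivial action, whose fiber over $0$ has one node. Then $M_s=S\times_{\PP^1}S'$ has one node, with the action of Section 2. Translating one of the two fibrations smooths it.

We use only curve classes contracted by the projection to $S'$. A connected fixed map then lies over $o$ or over one of the sections. Those over the sections miss the surgery, and we insert no point classes there. They multiply each generating series over $B$ by the same invertible factor, whose coefficients are entire in $t$. {\em We divide all invariants and covectors of these families by this factor.}

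In $M_e$ the fiber over $o$ is a smooth fiber $\Sigma$ of $S$. Its normal bundle is trivial, with weights $1$ and $-1$. By localization \cite{GP} and Mumford's relation, the theory of $M_e$ is that of $\Sigma$ with genus parameter $\e$, and $pt$ restricts to $-\omega$.

In the {\em elliptic family}, $S$ is a rational elliptic surface with an irreducible nodal fiber over $0$. The other fixed components have no odd cohomology, so restriction identifies $H^3(M_e)$ with $H^1(\Sigma)$. The monodromy is nontrivial, and hence the vanishing class $L$ is nonzero.

In the {\em rational family}, $S$ is a second copy of $S'$. Blowing up a product of fiber components gives a projective small resolution $M$. Its fiber over $o$ is a chain $\Sigma_1\cup\Gamma\cup\Sigma_2$. The fixed lines $\Sigma_1$ and $\Sigma_2$ have normal bundle $\OO(-1)\oplus\OO$, with weights $(1,-1)$ and $(-1,1)$. In place of an ample class we take $D$ with $D\cdot\Gamma=1$ and $D\cdot\Sigma_i=0$, and with weights $\frac12$ on $\Sigma_1$ and $-\frac12$ on $\Sigma_2$. Every effective contracted class specializes to the chain, so $D$ is nonnegative on it.

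Restriction to the fixed lines gives $pt=-\omega_2$ and $\Gamma=\omega_2-\omega_1$. Thus $\R=\K[\tau_j(\omega_1),\tau_j(\omega_2)]$. Let $\A_1,\A_2$ be the series $\A$ for $\Sigma_1,\Sigma_2$, with $w_0$ replaced by $w_0+\frac t2$ and $w_0-\frac t2$. By (\ref{pn}),
\begin{equation}\label{diff}
\A_2-\A_1=\e\sum_{n\geq0}p_n\frac{z^n}{n!},\qquad p_0=-t/\e.
\end{equation}
Fix $B=n_1\Sigma_1+n_2\Sigma_2$. For $f\in\R$, let $\Lambda(f)$ be the invariant of $M$. Let $\Lambda^e(f)$ be the invariant of $M_e$, where $\omega_1=\omega_2=\omega$. We can also insert $f$ in $M_b$, using fixed points away from $\Gamma$. This gives a {\em test covector} ${\sf m}_f$, and ${\sf m}_fV(f')=\Lambda(ff')$.

Put
$${\sf Z}_\pm(\A)=\e^{-2}\sum_{\pm m>0}\zeta(1-m)\,[z^m]\A(z)\A(-z).$$

\st{Lemma 4.1:}{Up to a factor depending only on $u,t$ and a sign depending only on $B$, $\Lambda(f)$ is obtained by applying $fe^{{\sf E}+{\sf T}}$ to ${\cal Z}_{\Sigma_1}{\cal Z}_{\Sigma_2}$, where
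$${\sf E}=\e^{-2}\sum_{d\geq1}\frac{\A_1(d)\A_2(-d)}{d},\qquad{\sf T}=-\frac{{\sf Z}_+(\A_1)+{\sf Z}_+(\A_2)}2+\frac{{\sf Y}(\A_1)-{\sf Y}(\A_2)}2,$$
and ${\sf Y}(\A)=\sum_j(w_j-\delta_{j1})\tau_j(\omega)$.}

\pf We localize. For a degree $d$ cover of $\Gamma$, the weights of $H^1$ of the normal bundle are $\pm j/d$ with $0<j<d$. The moving weights of $H^0$ of the tangent bundle are $\pm j/d$ with $0<j\leq d$. So the cover contributes $-1/d$, times $u^2=-\e^2$. It inserts $-\omega_1/(d^{-1}-\psi)$ and $-\omega_2/(-d^{-1}-\psi)$ at its two ends. An end which is free, or which carries one descendant of $1$, gives the nonpositive powers of $z$ in $\A_i$. Other unstable ends give zero, since $\omega^2=0$. This accounts for $\sf E$.

The vertices give the theories of the $\Sigma_i$ twisted by the inverse Euler class of the normal bundle. Apply the quantum Riemann-Roch theorem \cite{CG}. The rank terms of the two summands cancel, apart from replacing $u$ by $\e$. The $c_1$ terms give $-\frac12{\sf Z}_+$, since $B_m/m=-\zeta(1-m)$ for even $m>0$. The square root of the Euler class gives $\pm\frac12{\sf Y}$. $\Box$
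\vskip 0.1in

For $m\in\Z$, let $d_m(\lambda,\mu)$ be the smaller of the cardinalities of
\begin{equation}\label{sets}
\mathfrak S_\mu\setminus(\mathfrak S_\lambda+m)\qquad\mbox{and}\qquad(\mathfrak S_\lambda+m)\setminus\mathfrak S_\mu.
\end{equation}
The second set has $m$ more elements than the first. As rational functions of $e^\e$,
$$\e^{-2}\A_\lambda(d)\A_\mu(-d)=-\sum_{x\in\mathfrak S_\lambda,\ x'\notin\mathfrak S_\mu}e^{d\e(x-x')}.$$
Subtracting the value at $\lambda=\mu=\emptyset$, which belongs to the discarded components, leaves $-\sum_md_m(\lambda,\mu)e^{-dm\e}$. So Lemma 4.1, (C1) and the divisor equation give
\begin{equation}\label{sum}
\Lambda(f)|_{w=0}=\sum_{|\lambda|=n_1,\,|\mu|=n_2}W_{\lambda\mu}\,N_{\lambda\mu}(q)\,f(e^{tz/2}\A_\lambda,e^{-tz/2}\A_\mu),
\end{equation}
where $0\neq W_{\lambda\mu}\in\K$ and
$$N_{\lambda\mu}(q)=\prod_{m\in\Z}(1-qe^{-m\e})^{d_m(\lambda,\mu)}.$$

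The ring $\R$ has the basis $\Pi s_\nu$, where $\Pi$ is a monomial in the $\tau_j(pt)$ and $s_\nu$ is a Schur function of the $p_n$. We regard these as functions of $(\lambda,\mu)$ and $t$, as in (\ref{sum}). Let $d_m(\nu)$ be the number of boxes of $\nu$ with content $m$.

\st{Lemma 4.2:}{(i) Let $t=m\e$, and consider the pairs with $d_m(\lambda,\mu)=d$. On them the functions $\Pi s_\nu$ with $d_m(\nu)>d$ vanish, and those with $d_m(\nu)=d$ are linearly independent.\\
(ii) For every pair, $N_{\lambda\mu}s_\nu$ is divisible by $t^{d_0(\nu)}$.}

\pf (i) By (\ref{diff}), $p_n=\sum x_j^n-\sum y_j^n$, where $x$ and $y$ run over the two sets (\ref{sets}), shifted by $-m/2$ and scaled by $\e$. So $s_\nu$ is a supersymmetric Schur function. By the hook theorem \cite{BR}, these vanish exactly when $d_m(\nu)>d$, and the others are linearly independent. The points $(x,y)$ which occur are Zariski dense. Fixing $(x,y)$ prescribes $\mathfrak S_\mu$ only at finitely many places, and $\mathfrak S_\mu$ may still contain any number of arbitrary large elements. So the $\tau_j(pt)$ remain algebraically independent.

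(ii) Put $d=d_0(\lambda,\mu)$ and $r=d_0(\nu)$. By Giambelli's formula, $s_\nu$ is an $r\times r$ determinant of hooks. Its minors of size $d+1$ are Schur functions which vanish at $t=0$ by (i). So if $r>d$, then $t^{r-d}$ divides $s_\nu$. Also $t^d$ divides $N_{\lambda\mu}$. $\Box$

\section{The local theory of a node}

Let $\cal A$ be the ring of regular series in $\C[t]((q^{1/2}))$. In this section, the coefficient of each monomial in $w$ in a vector has finitely many nonzero coordinates, and these lie in $\C[t]((q^{1/2}))((u))$.

\subsection{A determinant}

\st{Proposition 5.1:}{If ${\sf m}v$ is regular for every test covector $\sf m$, then the vector $v$ is regular. If moreover every ${\sf m}v$ is divisible by $t^r$, then so is $v$.}

\pf First put $w=0$. In place of the divisor insertions, weight the curves in $P$ by $q^{h\cdot A}$ and those in $M_b$ by $q^{D\cdot A}$. We get a map $V^\circ:\R_{\leq n}\to\F_{\leq n}$ between the parts of degree at most $n$. Taking $f$ in ${\sf m}_f$ to be a multiple of the indicator function of a pair, we also get covectors ${\sf m}_{\lambda\mu}$ with entries in $\K[q]$ such that
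\begin{equation}\label{mv}
{\sf m}_{\lambda\mu}V^\circ(f)=N_{\lambda\mu}(q)f(\A_\lambda,\A_\mu).
\end{equation}

Both $\R$ and $\F$ are polynomial algebras with one generator of degree $1$ and two of each degree $j\geq2$. So $V^\circ$ is a square matrix. The sizes $|\eta|$ of the generators of $\F$ of degree $j$ add up to $j$. So do the sizes $|\nu|$ for the generators $p_j$ and $\tau_{j-2}(pt)$ of $\R$. Summing over the two bases in degree at most $n$, we get
\begin{equation}\label{count}
\sum|\eta|=\sum|\nu|.
\end{equation}

By the dimension axiom, $V^\circ(1)$ is the empty partition. Both $\Gamma$ and $pt$ can be specialized into tubes, so $V^\circ(f)$ is a polynomial in tube operators applied to it. If the curves in the tubes have total class $\beta\in H_2(Z)$, then the power of $q$ is $h_1\cdot\beta$, and $|\eta|=H\cdot\beta$. Hence the entries of $V^\circ$ lie in $\K[q]$. The matrix is block triangular, with nonequivariant diagonal blocks. Exchanging the rulings of $Z$ fixes $pt$ and changes the sign of $\gamma$. It follows that
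\begin{equation}\label{sym}
\det V^\circ(q)=\pm q^{\sum|\eta|}\det V^\circ(1/q).
\end{equation}

Let $q_0$ lie in an algebraic closure of $\K$. Suppose first that $q_0$ is not of the form $e^{m\e}$. Then no $N_{\lambda\mu}$ vanishes at $q_0$. By (\ref{mv}) there is a square matrix $\sf M$ of covectors ${\sf m}_{\lambda\mu}$ with $\det{\sf M}\det V^\circ\neq0$ at $q_0$. This applies to $q_0=0$, so $\det V^\circ$ has degree exactly $\sum|\eta|$ by (\ref{sym}).

Now let $q_0=e^{m\e}$. Multiplying $\A_1,\A_2$ by $e^{\pm m\e z/2}$ is an automorphism of $\R_{\leq n}$. So we may use the functions of Lemma 4.2(i) as a basis. For each $d$, choose as many pairs with $d_m(\lambda,\mu)=d$ as there are basis elements with $d_m(\nu)=d$, such that the matrix of values is invertible. The full matrix of values is then block triangular and invertible. For these rows, $\det{\sf M}\det V^\circ$ vanishes at $q_0$ to order exactly $\sum d_m(\nu)$.

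These orders add up over $m$ to $\sum|\nu|$, which is the degree of $\det V^\circ$ by (\ref{count}). So all of the vanishing belongs to $\det V^\circ$, and $\det{\sf M}\neq0$ at $q_0$ in every case. Therefore the maximal minors of the matrix $({\sf m}_{\lambda\mu})$ generate the unit ideal of $\K[q]$. This matrix thus has a left inverse on $\F_{\leq n}$ over $\K[q]\subset{\cal A}((u))$.

By the divisor equation, the test covectors at $w=0$ have the same span over $\K[t]$ as the ${\sf m}_{\lambda\mu}$, up to the diagonal factor $q^{|\eta|/2}$. So they too have a regular left inverse. Their higher coefficients in $w$ are regular. Both claims now follow by induction on the order in $w$. $\Box$

\subsection{Descendants of the identity}

Let $G'=-{\sf Z}_-(\A)+{\sf Z}_-(\A)|_{w=0}$, with $\omega=-pt$. Its term with index $m$ has degree at most $m+2$. The term with $m=-1$ vanishes, and the term with $m=-2$ is $G$. So the nonequivariant limit of $G'$ is $G$.

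\st{Proposition 5.2:}{(i) $V(f)$ is regular for every $f\in\R$.\\
(ii) $V(fs_\nu)$ is divisible by $t^{d_0(\nu)}$.\\
(iii) $V(e^{G'}f)|_{t=0}=|Q;f\ra$ for $f\in\K[\tau_j(pt)]$.}

\pf By Proposition 5.1 it is enough to prove the corresponding statements for $\Lambda$ and $\Lambda^e$.

Write $\A_1=e^{tz/2}\A_1^\circ$ and $\A_2=e^{-tz/2}\A_2^\circ$. Consider multilinear forms on $\C[z^{\pm1}]$ with values in $\cal A$, evaluated at the $\A_i^\circ$. Let $\cal B$ be the $\K$-algebra of their linear combinations. It contains $\R$ and $\sf T$. The functional $\Lambda$ extends to $\cal B$: by the string equation and the dimension axiom on the $\Sigma_i$, only finitely many coefficients of the $\A_i^\circ$ contribute to a given order in $u$ and $w$. The derivation $\xi_n:\A_i\mapsto-z\A_i^{(n+1)}$ preserves $\cal B$.

Conjugate the sum of the constraints (C2) for $\Sigma_1$ and $\Sigma_2$ by $e^{{\sf E}+{\sf T}}$. We get
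\begin{equation}\label{rec}
\Xi_n\Lambda(f)=\Lambda(\xi_nf-\Omega_nf),\qquad\Omega_n=2{\sf X}_n(\A_1)+2{\sf X}_n(\A_2)-\xi_n({\sf E}+{\sf T}).
\end{equation}
Although $\sf E$ is not in $\cal B$, we claim that $\xi_n\sf E$ is. With ${\sf H}_n={\sf H}_n(\A_1,\A_2)$, the derivative ${\sf H}_n'$ telescopes, and
$$\xi_n{\sf E}=-\e^{-2}\sum_{d\geq1}\big(\A_1^{(n+1)}(d)\A_2(-d)-\A_1(d)\A_2^{(n+1)}(-d)\big)=-\e^{-2}\sum_{d\geq1}{\sf H}_n'(d).$$
When the $\A_i^\circ$ are Laurent polynomials, ${\sf H}_n$ is a combination of functions $e^{tz}z^m$ over $\C[t]$. For each of them the sum over $d$ is
\begin{equation}\label{li}
t\,{\rm Li}_{-m}(q)+m\,{\rm Li}_{1-m}(q)=\sum_{j\geq0}(m+j)\zeta(1-m-j)\frac{t^j}{j!},
\end{equation}
where $0\cdot\zeta(1)$ means $-1$. Indeed, for $m\notin\Z$ the singular terms in the expansion ${\rm Li}_s(e^t)=\Gamma(1-s)(-t)^{s-1}+\sum_j\zeta(s-j)t^j/j!$ cancel, and the case $m\in\Z$ follows by continuity. So (\ref{li}) is regular, and $\Omega_n\in\cal B$.

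The equations (\ref{rec}) express each order of $\Lambda$ in $w$ through the previous order. The order zero is (\ref{sum}), which is regular. This proves (i).

Let $J_r\subset\cal B$ be the ideal generated by the $t^js_\nu$ with $j+d_0(\nu)\geq r$. By (\ref{diff}), $\xi_np_m=-mp_{m+n}$. The span of the $s_\nu$ with $d_0(\nu)\geq r$ is the kernel of $p_m\mapsto\sum_{j<r}(x_j^m-y_j^m)$. If $p_0$ is replaced by zero, $\xi_n$ comes from a vector field in $x,y$, and so preserves this kernel. The one remaining term is $-p_0\,\partial/\partial p_1$, for $n=-1$. It removes one box and supplies a factor $t$. Hence $\xi_nJ_r\subset J_r$. By Lemma 4.2(ii), $t^r$ divides $\Lambda(J_r)$ at $w=0$. By (\ref{rec}) it does so to all orders. This proves (ii).

Now let $t=0$. Since $N_{\lambda\mu}(1)=0$ for $\lambda\neq\mu$, the same induction shows that $\Lambda(f)$ depends only on the restriction of $f$ to $\A_1=\A_2=\A$. There ${\sf T}=-{\sf Z}_+$. Also $\xi_n(\A(z)\A(-z))=-z{\sf H}_n'$, so the constant term of (\ref{li}) gives
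$$\xi_n{\sf E}=\xi_n({\sf Z}_++{\sf Z}_-)+2{\sf X}_n.$$
Thus $\Omega_n$ restricts to $2{\sf X}_n+\xi_nG'$. It follows that $f\mapsto\Lambda(e^{G'}f)$ satisfies (\ref{rec}) with $2{\sf X}_n$ in place of $\Omega_n$. By (C2), so does $\Lambda^e$. At $w=0$ the two functionals agree, since both are the value of ${\sf m}_f$ on the empty partition. So they are equal, which proves (iii). $\Box$

\subsection{Vanishing cycles}

Let $\M_r$ be the tensor product of $\K[\tau_j(pt)]$ with the space of polynomials in $x_1,\dots,x_r,y_1,\dots,y_r$ which are alternating in $x$ and in $y$. Put $\M=\bigoplus_r\M_r$. Take the symbol $\{f\}$ of the introduction with $d_i=1$. It depends only on the alternating part of $f$, and we use it to denote that part. By Giambelli's formula, this identifies $\M$ with the span of the $\Pi s_\nu/t^{d_0(\nu)}$, graded like $\R$. In Frobenius notation the Murnaghan-Nakayama rule \cite[I.3]{Mac} becomes
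\begin{equation}\label{MN}
\tau_b(\Gamma)\{f\}=\e^{-1}\Big\{\sum_{j=1}^r(x_j-y_j)g_b(x_j,y_j)f\Big\}+t\,\{g_b(x_0,y_0)f\}.
\end{equation}
The first term lengthens an arm or a leg. The second adds a hook, and lies in $\M_{r+1}$.

\st{Lemma 5.3:}{The map $f\mapsto V(e^{G'}f)$ is an isomorphism $\M[[t,w]]\to(\F\otimes\K)[[t,w]]$. Both it and its inverse respect the filtration by degree.}

\pf The map is defined by Proposition 5.2. The filtered pieces of $\M$ and $\F$ have equal dimensions, so it is enough to prove injectivity at $t=w=0$. Given $f\neq0$, let $r$ be the largest index for which $f$ has a component in $\M_r$. If $d_0(\lambda,\mu)=r$, then $N_{\lambda\mu}$ vanishes to order exactly $r$ at $t=0$. So the value of $N_{\lambda\mu}f$ at $t=0$ involves only that component. It is nonzero for some pair by Lemma 4.2(i). $\Box$
\vskip 0.1in

We identify the two spaces. By Lemma 2.1(iii), $\CC_b(t,0,\dots)$ becomes the operator (\ref{MN}). For $a=(a_1,\dots,a_r)$ put
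$$\Psi_a=K_{a_1}\cdots K_{a_r}|Q\ra,\qquad\Psi'_a=\Big\{\prod_{j=1}^r\Big(g_{a_j}(x_j,y_j)\sum_b\theta_b\,g_b(x_j,y_j)\Big)\Big\}.$$
Each factor in $\Psi_a'$ is odd, and $g_0=1$. So (\ref{MN}) gives
\begin{equation}\label{bock}
\kappa(t,0,\dots)\Psi'_a=t\,\Psi'_{(0,a)}.
\end{equation}
In particular, at $t=0$ both $\Psi_a$ and $\Psi'_a$ are cocycles for $\kappa$.

\st{Proposition 5.4:}{$\Psi_a-\Psi_a'$ is a coboundary. The same holds in the nonequivariant limit.}

\pf For $r=0$ this is Proposition 5.2(iii). We use induction on $r$, and take $N\geq r$. Write $\Psi_{a,b}$ for the coefficient of $\theta_{b_1}\cdots\theta_{b_r}$. Let $\mathfrak a$ be the ideal generated by the $\CC_b(0)$. Coboundaries vanish modulo $\mathfrak a$.

\vskip 0.05in\noindent{\bf Step 1.} We compute the Koszul cohomology. The space $\M_s$ is free of rank one over $\K[\tau_j(pt)][x,y]^{S_s\times S_s}$. On it $\CC_b$ acts as a nonzero multiple of $\sum_j(x_j^{b+1}-y_j^{b+1})$. The elements $\CC_0,\dots,\CC_{s-1}$ belong to a set of free generators of this ring, and they generate $\mathfrak a$. Hence $\kappa=\sum_{j<s}\CC_j\theta'_j$, where $\theta'_j-\theta_j$ is a combination of the $\theta_b$ with $b\geq s$. So for $s\leq N+1$ the cohomology is
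$$\theta'_0\cdots\theta'_{s-1}\wedge\textstyle\bigwedge(\theta_s,\dots,\theta_N)\otimes\M_s/\mathfrak a\M_s.$$
For larger $s$ it is concentrated in degree $N+1$. Thus an $r$-cocycle is a coboundary as soon as it vanishes modulo $\mathfrak a$. If $s\geq1$, its reduction is a multiple of $\theta'_0$. So the reduction vanishes if it does not involve $\theta_0$.

\vskip 0.05in\noindent{\bf Step 2.} The claim holds when $a_1=0$. Let $v$ be a cocycle and let $v(t)$ be any lift of it. The class of $\kappa(t,0,\dots)v(t)/t$ at $t=0$ depends only on the class of $v$. The constant lift in $\F$ gives $K_0v$. By (\ref{bock}), the constant lift of $\Psi'_{a'}$ in $\M$ gives $\Psi'_{(0,a')}$. Now apply the induction hypothesis to $a'=(a_2,\dots,a_r)$.

\vskip 0.05in\noindent{\bf Step 3.} Modulo $\mathfrak a$, both $\Psi_{a,b}$ and $\Psi'_{a,b}$ are alternating in $a$ and unchanged by exchanging $a$ with $b$.

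For $\Psi$, the first property holds because the $K_a$ anticommute on cohomology. After averaging over the orderings of $a$, the second follows from the symmetry in Lemma 2.1(ii).

For $\Psi'$, note that setting $x=y=X$ embeds $\M_r/\mathfrak a\M_r$ in a polynomial ring. The element $\Psi'_{a,b}$ is the alternating part of $\prod_jg_{a_j}(x_j,y_j)\det(g_{b_l}(x_j,y_j))$. Consider a term in which $x$ and $y$ are permuted by $\sigma\neq\sigma'$. Its determinant vanishes at $x=y=X$, because
$$\sum_j(X_{\sigma(j)}-X_{\sigma'(j)})\,g_b(X_{\sigma(j)},X_{\sigma'(j)})=0\quad\mbox{for all }b.$$
So, up to a constant depending only on $r$, $\Psi'_{a,b}$ reduces to
\begin{equation}\label{red}
\det(X_j^{a_l}/a_l!)\,\det(X_j^{b_l}/b_l!).
\end{equation}
This has both properties.

By Steps 2 and 3, $\Psi_{a,b}-\Psi'_{a,b}$ vanishes modulo $\mathfrak a$ whenever $0$ occurs in $a$ or in $b$. By Step 1, the components of $\Psi_a-\Psi'_a$ in the $\M_s$ with $s\geq1$ are coboundaries. There remains the component $\phi_{a,b}\in\M_0[[w]]=\K[\tau_j(pt)][[w]]$, which vanishes when $0$ occurs in $a$.

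\vskip 0.05in\noindent{\bf Step 4.} We show that $\phi=0$. Regard an array indexed by $a,b$ as a bilinear function of the two alternating polynomials in (\ref{red}). Call it {\em balanced} if a symmetric factor can be moved from one argument to the other. The array (\ref{red}) is balanced. So is the determinant in (C3), since it is a linear function of the product (\ref{red}).

Let $\sf e$ be a covector of the elliptic family, in any degree and with any descendants of $pt$. Choose $\delta$ with $(L,\delta)=1$. By Proposition 3.1(i), $\sf e$ kills the image of every $\CC_b$. By Proposition 3.1(ii) and (C3), the array ${\sf e}\Psi_{a,b}$ is balanced. Using Proposition 5.2(iii), we conclude that
$${\sf e}|Q;\phi_{a,b}\ra={\sf e}\Psi_{a,b}-{\sf e}\Psi'_{a,b}$$
is balanced. The numbers ${\sf e}|Q;f\ra$ determine $f\in\M_0[[w]]$, as one sees by applying (C1) to the lowest order in $w$. Hence $\phi$ is balanced. Every alternating polynomial is a symmetric multiple of the one with $a=(0,1,\dots,r-1)$, for which $\phi$ vanishes. So $\phi=0$.

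Finally, $\kappa$ is homogeneous on $\M$. So the part of $\Psi_a-\Psi'_a$ of top degree $\sum a_j$ is again a coboundary. This is the nonequivariant statement. $\Box$

\section{Proofs of the Main Theorems}

All invariants in this section are nonequivariant.

\vskip 0.1in\noindent{\bf Proof of Theorem A and Corollary A.1}\vskip 0.1in

The part of top degree in Proposition 5.2 says that
\begin{equation}\label{loc}
V(f)\mbox{ is regular for }f\in\K[\tau_j(pt)],\qquad V(e^G)|_{t=0}=|Q\ra.
\end{equation}
Theorem A follows from (\ref{glue}). For the corollary, form the generating series over $F$ and $B$, and take logarithms. The scalar part of $G$ affects only $B=0$. The rest of $e^{kG}$ replaces $\tau_j(1)$ by $\tau_j(1)+2k\zeta(3)\tau_{j-3}(pt)$. $\Box$

\vskip 0.1in\noindent{\bf Proof of Corollary A.2}\vskip 0.1in

This is the only place where we use symplectic invariants. By \cite[\S2]{LR}, after a deformation $M$ contains disjoint spheres with normal bundle $\OO(-1)^2$. Moreover, $M$ and $M_e$ have symplectic cuts consisting of the same $M_b$ and of copies of $P$ and of $Q$ respectively. Comparing Euler characteristics shows that there are $k$ copies. The descendant form of the gluing formula \cite[Theorem D]{LR} gives (\ref{glue}). The covector is again a finite sum, since the area of a curve in $M_b$ is bounded by that of $B$. So it is enough to prove (\ref{loc}) for the symplectic relative invariants.

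Cut a copy of $R$ off $P$ and off $Q$ around $Z$. Consider the covectors of $R$, relative to its inner section, with descendants supported on the outer section. Pairing our vectors with them gives absolute invariants of $P$ and $Q$. These agree with the algebraic ones \cite{S}. Hence (\ref{loc}) holds after pairing.

A covector of degree $n$ on the outer section vanishes on the $\eta$ with $|\eta|>n$. On those with $|\eta|=n$ only fiber classes contribute. At $w=0$ these restrictions span the dual space over $\K$, by the triangularity which underlies the correspondence between absolute and relative invariants \cite[\S2]{MP}, \cite[\S5]{HLR}. So these covectors have a left inverse with coefficients entire in $t$. The induction at the end of the proof of Proposition 5.1 now gives (\ref{loc}). $\Box$

\vskip 0.1in\noindent{\bf Proof of Theorem B}\vskip 0.1in

The right side of (\ref{main}) is holomorphic at $t=0$ by Proposition 5.2(ii) and (\ref{glue}). Both sides are unchanged when the pairs are reordered, so assume $i_1\leq\dots\leq i_r$. Let $a(i)$ be the list of the $a_j$ with $i_j=i$. By Proposition 3.1(ii), the left side is the coefficient of $\vartheta_1\cdots\vartheta_r$ in
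$$\la M_b;F|\,\Psi_{a(1)}\otimes\dots\otimes\Psi_{a(k)}.$$
Every factor is a cocycle. So changing one factor by a coboundary changes the product by an element in the image of $\sum_i\kappa^{(i)}$. The covector kills this image by Proposition 3.1(i). By Proposition 5.4 we may therefore replace each $\Psi_{a(i)}$ by $V(e^G\Psi'_{a(i)})|_{t=0}$. The coefficient of $\vartheta_1\cdots\vartheta_r$ in $\prod_i\Psi'_{a(i)}$ is $\Theta$. Now (\ref{glue}) gives (\ref{main}). $\Box$

\vskip 0.1in\noindent{\bf Proof of Corollary B.1}\vskip 0.1in

Take $w=0$, $r=1$ and $a_1=b_1=0$. Then $G=0$ and $\Theta=(L_i,\delta)\tau_0(\Gamma_i)/(d_it)$. The sum over $A$ is finite, because $V^\circ$ is polynomial in $q$. By the vanishing in Proposition 3.1(ii), the classes $L_i$ and $\delta$ lie on the same connected component of the domain. So we may divide (\ref{main}) by the identity of Theorem A to pass to connected invariants. The limit is then the derivative at $t=0$ of $\sum_Ae^{tD\cdot A}\la\Gamma_i,\alpha_1,\dots,\alpha_n\ra^M_{g,A}$, multiplied by $(L_i,\delta)/d_i$. $\Box$

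\vskip 0.1in\noindent{\bf Proof of Corollary B.2}\vskip 0.1in

By the Picard-Lefschetz formula and the vanishing cycle sequence, $E_2$ is spanned by the $L_i$, and $E_2\oplus E_3$ is the image of $H^3(M_s)$. For $m\neq3$ the limit structure on $H^m(M_e)$ is pure, and every class comes from $M_s$.

The class $\Omega$ of Section 3 is algebraic. So its image in the limit cohomology of $M_e^n$ lies in $F^p\cap\overline{F^p}\cap W_{2p}$ for some $p$, and hence in Deligne's summand $I^{p,p}$. Deligne's splitting is compatible with tensor products and duals \cite{PS}. So an invariant vanishes unless the weights of its insertions add up to the sum of their degrees. This means that $E_2$ and $E_4$ occur equally often. Every such invariant is a linear combination of coefficients of the left side of (\ref{main}). $\Box$

\end{document}
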